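\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathrm C}
\newcommand{\W}{d_{\mathrm{MKW}}}
\newcommand{\q}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\nnorm}[1]{\left|\!\left|\!\left|#1\right|\!\right|\!\right|}
\newcommand{\hn}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
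\newcommand{\av}[1]{\frac1N\sum_{#1}}

\title[Propagation of chaos above regularity $-1/2$]{Propagation of chaos for interaction kernels of H\"older regularity above $-1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantitative propagation of chaos for Brownian particles whose interaction kernel lies in the H\"older--Besov space $\CC^\alpha$ for some $\alpha>-1/2$, and so may be a distribution. No structure is imposed on the kernel, and the initial law needs only a moment. Given more than two moments, the Wasserstein error created by the dynamics has the order of the error for independent samples (up to $\sqrt{\log N}$ in dimension one), uniformly on bounded time intervals and with Gaussian deviations of order $N^{-1/2}$. An example shows that the result fails at $\alpha=-1/2$. The same proof applies to second order systems.
\end{abstract}
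\maketitle

\section{Introduction}
Let $N\ge2$ particles move in $\R^d$ according to
\begin{equation}\label{eq:first}
dX^i_t=\av{j\ne i}K(X^i_t,X^j_t)\,dt+dB^i_t,\qquad (X_0^i)_{i=1}^N\text{ i.i.d.\ with law }f_0,
\end{equation}
where the $B^i$ are independent Brownian motions. Propagation of chaos is the statement that the empirical measure $\mu^N_t=\av i\delta_{X^i_t}$ stays close to the solution of
\begin{equation}\label{eq:limit}
\partial_tf_t+\nabla\cdot(b_tf_t)-\tfrac12\Delta f_t=0,\qquad b_t(x)=\int K(x,y)\,f_t(dy).
\end{equation}
We ask how rough $K$ may be, and how much the roughness costs in the rate.

Holding \cite{Holding} treated kernels that are H\"older continuous with exponent $\alpha>0$. He bounded the Wasserstein error in a sub-Gaussian norm by $N^{-\gamma}$, with $\gamma<1/(2+(d+2)/\alpha^2)$, and asked whether the barrier at $\alpha=0$ can be crossed. Entropy methods and Girsanov's theorem have since given rates for bounded and for suitably integrable kernels \cite{Lacker23,HRZ,HZZ}. These arguments need $K$ to be a function. The results we know for kernels that are distributions require a special structure, a mollification depending on $N$, or a noise rougher than Brownian motion (see Section~\ref{sec:prior}).

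\textbf{Main result:} Propagation of chaos holds for \emph{every kernel of H\"older regularity $\alpha>-1/2$}, at a rate that does not depend on $\alpha$. The rate is \emph{optimal} when $d\ge2$ and $f_0$ has more than two moments. At $\alpha=-1/2$ the result is \emph{false}.

\emph{Second order systems.} We treat at the same time the Langevin system for $Z^i=(X^i,V^i)$,
\begin{equation}\label{eq:second}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\av{j\ne i}K(Z^i_t,Z^j_t)\,dt-\kappa V^i_t\,dt+dB^i_t,
\end{equation}
with $\kappa\in\R$ and i.i.d.\ initial data of law $f_0$. Here $\mu^N_t=\av i\delta_{Z^i_t}$, and the limit equation is
\begin{equation}\label{eq:limit2}
\partial_tf_t+v\cdot\nabla_xf_t+\nabla_v\cdot((b_t-\kappa v)f_t)-\tfrac12\Delta_vf_t=0,\qquad b_t(z)=\int K(z,z')\,f_t(dz').
\end{equation}

\textbf{Main result:} The same estimate holds for kernels of anisotropic regularity above $-1/2$, and this threshold is again sharp. For forces depending only on the positions, the condition $\alpha>2/3$ of \cite{Holding} becomes $\alpha>-1/6$.

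\subsection{Layout of the paper}
Section~\ref{sec:main} states the results, and Section~\ref{sec:prior} describes earlier work and the method. Section~\ref{sec:apriori} contains a priori estimates. Section~\ref{sec:fluct} is the core of the proof: it compares the drift of the particles with the limit drift. The theorems are deduced in Section~\ref{sec:chaos}, and the counterexample is in Section~\ref{sec:counter}. Appendix~\ref{sec:app} collects bounds on the free semigroup.

\subsection{Preliminaries}
Fix $T<\infty$. Both systems have the form
\[
dZ^i_t=LZ^i_t\,dt+\iota\Big(\av{j\ne i}K(Z^i_t,Z^j_t)\,dt+dB^i_t\Big),\qquad Z^i_t\in\R^D.
\]
For \eqref{eq:first} we take $D=d$, $L=0$ and $\iota=\mathrm{Id}$. For \eqref{eq:second} we take $D=2d$, $L(x,v)=(v,-\kappa v)$ and $\iota v=(0,v)$. Put $\Gamma_t=e^{tL}$.

The coordinates on which the noise acts have \emph{weight} $1$, and the positions in \eqref{eq:second} have weight $3$. For $z\in(\R^D)^n$ let $z_{(1)}$ and $z_{(3)}$ be the parts of weight $1$ and $3$; the latter is absent in the first order case. We write $\nabla$ for the gradient in $z_{(1)}$ and $\nabla_z$ for the full gradient. Set
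\[
\rho(z)=|z_{(1)}|+|z_{(3)}|^{1/3},\qquad |z|_\sigma=\sigma^{-1/2}|z_{(1)}|+\sigma^{-3/2}|z_{(3)}|,
\]
and note that
\begin{equation}\label{eq:linearise}
\rho(z)^{1/2}\lesssim\sigma^{1/4}(1+|z|_\sigma)\qquad\text{for every }\sigma>0.
\end{equation}

\begin{definition}[H\"older spaces]
Fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. On $(\R^D)^n$ let $S_j$ be the Fourier multiplier $\prod_l\chi(2^{-ja_l}\xi_l)$, where $a_l$ is the weight of the $l$th coordinate. Let $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. Define
\[
\norm g_\alpha=\sup_{j\ge0}2^{j\alpha}\norm{\Delta_jg}_\infty,\qquad [g]_\alpha=\norm{\nabla_z\Delta_0g}_\infty+\sup_{j\ge1}2^{j\alpha}\norm{\Delta_jg}_\infty,
\]
and let $\CC^\alpha$ be the space of tempered distributions with $\norm g_\alpha<\infty$.
\end{definition}
In the first order case $\CC^\alpha=B^\alpha_{\infty,\infty}$, which is the usual H\"older space for $\alpha\in(0,1)$. The norm is unchanged if $g$ is viewed as a function of more variables. For $\alpha<0$ it is equivalent to $\sup_j2^{j\alpha}\norm{S_jg}_\infty$. We call a function \emph{smooth} if it and all its derivatives are bounded.

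We write $\ip\psi\mu=\int\psi\,d\mu$. The space $\mathrm P_p$ consists of the probability measures with finite $p$th moment, and $\W(\mu,\mu')$ is the supremum of $\ip\varphi{\mu-\mu'}$ over $1$-Lipschitz $\varphi$. As in \cite{Holding}, $\nnorm Y_m$ is the $\mathrm L^m(\PP)$ norm and $\nnorm Y=\sup_{m\ge1}m^{-1/2}\nnorm Y_m$ is the sub-Gaussian norm.

We use two standard tools.
\begin{itemize}
\item \emph{The singular Gr\"onwall inequality} \cite[Lemma 7.1.1]{Henry}. Let $c,c'\in[0,1)$. If $y\ge0$ is integrable and $y(t)\le at^{-c}+C\int_0^t(t-r)^{-c'}y(r)\,dr$ on $(0,T]$, then $y(t)\lesssim at^{-c}$.
\item \emph{Chaining} \cite[\S2.2]{VW}. If a continuous process on a cube, with values in a normed space, satisfies $\nnorm{\,|Y_z-Y_{z'}|\,}\le|z-z'|^c$, then its H\"older seminorm of any order $c'<c$ has sub-Gaussian norm $\lesssim1$.
\end{itemize}

\section{Main results}\label{sec:main}
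\subsection{Propagation of chaos}
A distribution cannot be evaluated along trajectories, so solutions are defined by approximation. The following holds for both systems.

\begin{proposition}[Construction of solutions]\label{prop:solutions}
Let $K\in\CC^\alpha$ with $\alpha\in(-1/2,0)$, and let $f_0\in\mathrm P_p$ with $p>1$. Let $K_n$ be smooth kernels converging to $K$ in $\CC^{\alpha'}$ for some $\alpha'\in(-1/2,\alpha)$, for instance $K_n=S_nK$.

Then for each $N$ the laws of the particle systems with kernel $K_n$ converge weakly on path space. The solutions $f^n_t$ of the limit equation converge in total variation and in $\W$, uniformly in $t\le T$. The limits do not depend on the sequence, and $f=\lim f^n$ solves the limit equation in the sense of distributions.
\end{proposition}
We call these limits \emph{the solutions} with kernel $K$. For H\"older continuous $K$ they are the usual ones, by Girsanov's theorem. For $2\ne p>1$ put
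\[
r_N=\begin{cases}N^{-1/D},&D\ge3,\\ \sqrt{(\log N)/N},&D\le2,\end{cases}\qquad\qquad \q=\min\Big(1,\frac{2p}{p+2}\Big).
\]

\subsubsection{First order systems}
Here $D=d$. Since the spaces $\CC^\alpha$ decrease with $\alpha$, it is enough to consider negative $\alpha$.

\begin{theorem}[Propagation of chaos for first order systems]\label{thm:first}
Let $\alpha\in(-1/2,0)$, $K\in\CC^\alpha(\R^d\times\R^d;\R^d)$ and $f_0\in\mathrm P_p(\R^d)$ with $2\ne p>1$. There is a constant $C$, depending only on $d,T,\alpha,p,\norm K_\alpha$ and the $p$th moment of $f_0$, such that the solutions of \eqref{eq:first} and \eqref{eq:limit} satisfy the following for all $N\ge2$.
\begin{enumerate}
\item \textbf{Wasserstein distance:} For every $\theta\ge r_N$, with $c=1$,
\begin{equation}\label{eq:main}
\PP\Big(\sup_{t\in[0,T]}\W(\mu^N_t,f_t)>c\,\W(\mu^N_0,f_0)+C(\theta+\theta^{\q})\Big)\le Ce^{-N\theta^2}.
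\end{equation}
\item \textbf{Bounded observables:} For every $t\le T$ and every bounded Borel $\psi$,
\begin{equation}\label{eq:observables}
\nnorm{\ip\psi{\mu^N_t-f_t}}\le C\norm\psi_\infty N^{-1/2}.
\end{equation}
\end{enumerate}
\end{theorem}
Taking $\theta=yr_N$ with $y\ge1$ gives the estimate in the form of \cite[Theorem 2.1]{Holding}.

\begin{corollary}\label{cor:main}
Under the assumptions of Theorem~\ref{thm:first},
\[
\nnorm{\sup_{t\in[0,T]}\W(\mu^N_t,f_t)-\W(\mu^N_0,f_0)}\le Cr_N^{\q}.
\]
\end{corollary}
If $p>2$ and $d\ge3$, then $\E\,\W(\mu_0^N,f_0)\lesssim N^{-1/d}$ by \cite{FG}. Hence in that case $\E\sup_{t\le T}\W(\mu^N_t,f_t)\lesssim N^{-1/d}$.

\begin{remark}
The kernels in both cases of \cite[Theorem 2.1]{Holding} are covered, and $r_N^\q$ improves the rate there for every $d$ and $p$. The weighted integrability assumptions on the density of $f_0$ are removed, and $f_0$ may be a Dirac mass.

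We omit the term $j=i$ because a distribution has no trace on the diagonal. For bounded $K$ it can be restored. This changes the law by a Girsanov density with second moment at most $\exp(T\norm K_\infty^2/N)$, so the estimates persist by the Cauchy--Schwarz inequality.
\end{remark}

\begin{remark}\label{rem:optimal}
Let $p>2$. For $D\ge3$ the rate is optimal, since any measure on $N$ points is at distance $\gtrsim N^{-1/D}$ from a given density. For $D=2$ it is the exact order for independent uniform samples \cite{AKT}. For $D=1$ it exceeds the independent rate by $\sqrt{\log N}$, a factor that we have not removed. We do not claim that the exponent $\q$ is optimal when $p<2$.
\end{remark}

\subsubsection{Second order systems}
Now $D=2d$ and the spaces $\CC^\alpha$ are anisotropic.

\begin{theorem}[Propagation of chaos for second order systems]\label{thm:second}
Let $f_0\in\mathrm P_p(\R^{2d})$ with $2\ne p>1$, and assume one of the following.
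\begin{enumerate}
\item \textbf{Phase space interactions:} $K\in\CC^\alpha(\R^{2d}\times\R^{2d};\R^d)$ with $\alpha>-1/2$.
\item \textbf{Position interactions:} $K=K(x,x')$ lies in the isotropic space $B^\alpha_{\infty,\infty}(\R^d\times\R^d;\R^d)$ with $\alpha>-1/6$.
\end{enumerate}
Then the solutions of \eqref{eq:second} and \eqref{eq:limit2} satisfy \eqref{eq:main} and \eqref{eq:observables}. Here $c=\sup_{t\le T}\norm{\Gamma_t}^2$, and $C$ depends also on $\kappa$.
\end{theorem}
Case (2) is contained in case (1). Indeed, on functions of the positions $S_j$ acts as the isotropic cutoff at frequency $2^{3j}$, so $B^\alpha_{\infty,\infty}\subset\CC^{3\alpha}$ for $\alpha<0$.

\begin{remark}
The exponents in \cite[Theorem 2.2]{Holding} are computed with the entropy of Lipschitz functions in dimension $d$ rather than $2d$. In high dimension they can exceed $1/(2d)$. By Remark~\ref{rem:optimal}, no such exponent is possible for $\E\,\W(\mu^N_t,f_t)$.
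\end{remark}

\subsection{Failure at regularity $-1/2$}
\begin{proposition}\label{prop:counter}
Let $d\ge1$ and let $f_0$ be uniform on $[0,2\pi]^d$. There is $W\in\CC^{-1/2}(\R^d;\R^d)$ with mollifications $W_M=S_{n_M}W$, $n_M\to\infty$, such that the following holds. For every kernel $K(x,y)=W_M(x-y)$ the solution $f$ of \eqref{eq:limit} is the heat flow of $f_0$, but for every fixed $N\ge2$,
\[
\W(\mu^N_T,f_T)\to\infty\quad\text{in probability as }M\to\infty.
\]
\end{proposition}
These kernels are bounded in $\CC^{-1/2}$. So both Proposition~\ref{prop:solutions} and Theorem~\ref{thm:first} fail at $\alpha=-1/2$, even for convolution kernels. Taking $K=W_M(v-v')$ and $\kappa=0$ shows the same for Theorem~\ref{thm:second}(1).

\section{Prior work and discussion}\label{sec:prior}
\subsection{Lipschitz and H\"older interactions}
Lipschitz kernels are handled by the synchronous coupling \cite{Sznitman}. Holding \cite{Holding} reached $\alpha>0$ by combining stability of the limit equation with a law of large numbers that is uniform over drifts. Galeati, L\^e and Mayorcas \cite{GLM} obtained the rate $N^{-1/2}$ for trajectories and for individual Lipschitz observables. They allow distributional kernels for fractional noise of Hurst index below $1/2$, but for Brownian noise they need $\alpha>0$.

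\subsection{Bounded and integrable interactions}
For bounded kernels see \cite{JW16,Lacker18}. Lacker \cite{Lacker23} proved the sharp entropy bound $k^2/N^2$ for $k$ particles. Kernels in $\mathrm L^p$ with $p>d$ are treated in \cite{HHMT,HRZ,CRT}. Hao, Zhang and Zhao \cite{HZZ} proved the path space entropy bound $k/N$ for first and second order systems with kernels in a Kato class.

Our class neither contains these integrable classes nor is contained in them. In the first order case it includes all convolution kernels in $\mathrm L^p(\R^d)$ when $p>2d$. On the other hand, an element of $\CC^\alpha$ with $\alpha<0$ need not even be a measure.

\subsection{Distributional interactions}
Jabin and Wang \cite{JW18} allow $K\in\mathrm W^{-1,\infty}$ on the torus, provided that $\operatorname{div}K\in\mathrm W^{-1,\infty}$ and the limit density is regular and positive. Singular gradient kernels are treated in \cite{BJW}. For general Besov kernels the limit equation has been solved \cite{CJM}, and it has been derived from particles whose interaction is mollified at a scale depending on $N$ \cite{HJMRZ}. Bondi, Issoglio and Russo \cite{BIR} prove tightness for particles driven by a distributional external field multiplied by a H\"older mean-field factor.

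For a single SDE the range $\alpha>-1/2$ is well known \cite{FIR,IPRT}, as is the breakdown of the theory below it \cite{KP}. The issue here is uniformity in $N$.

\subsection{The method}
Entropy estimates on path space start from the square of the difference between the particle drift and $b_t$. This square is meaningless when $K$ is a distribution. We integrate in time first, and study the \emph{drift error}
\begin{equation}\label{eq:A}
A^i_t=Q^i_t-\int_0^tb_r(Z^i_r)\,dr,\qquad Q^i_t=\av{j\ne i}\int_0^tK(Z^i_r,Z^j_r)\,dr.
\end{equation}
Each particle solves the limit SDE perturbed by $A^i$. The backward equation of the limit SDE therefore bounds $\mu^N-f$ by an independent-sampling error plus Young integrals against the $A^i$. Conversely, a two-particle backward equation bounds the $A^i$ by $\mu^N-f$ plus Young integrals with a small prefactor. The paths $A^i$ have time regularity $1+\alpha/2$ and the integrands have regularity $(1+\alpha)/2$. These add up to more than $1$ exactly when $\alpha>-1/2$.

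Two points keep the loop linear and preserve Gaussian tails. We evaluate the Young sums at \emph{right} endpoints, so that the small factor lies in the past and the rough factor can be estimated conditionally. We also dominate the displacements of all particles jointly, in convex order, by independent Gaussians.

Several ingredients are borrowed. The use of stability for the limit dynamics, and the comparison with the initial error, come from \cite{Holding}. The two-particle equation is an instance of the It\^o--Tanaka trick \cite{FGP}. Lemma~\ref{lem:apriori} is a variant of stochastic sewing \cite{Le}, and deducing bounds on the limit from bounds on the particles follows \cite{GLM}. Convex comparison of martingales with Brownian motion goes back to \cite{Hajek}. Section~\ref{sec:chaos} uses the dyadic shells of \cite{FG}, the Fourier approach of \cite{BL}, and Gaussian perturbation of the test function as in \cite{CG}.

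\subsection{Open questions}
We do not know the true threshold for position interactions in \eqref{eq:second}. Velocity averaging suggests that it lies below $-1/6$. We also do not know whether the bound $k/N$ of \cite{Lacker23} on the total variation error for $k$ particles extends to $\alpha<0$.

\section{A priori estimates}\label{sec:apriori}
Until the last step of Section~\ref{sec:chaos} the kernel $K$ is smooth, and $\beta=-\alpha\in(0,1/2)$. Implied constants depend only on the quantities listed in the theorems. In particular they do not depend on $N$ or on higher norms of $K$. We write $P_\sigma$ for the semigroup of independent particles with the free dynamics $dZ=LZ\,dt+\iota\,dB$, and use the bounds of Lemma~\ref{lem:free} throughout.

\subsection{Gaussian domination}
Let $G^i=1+|\mathsf g^i|$, where the $\mathsf g^i$ are independent standard Gaussian vectors in $\R^d$. For a random family $Y=(Y^i)_{i=1}^N$ let $\nnorm Y_*$ be the infimum of those $c$ for which
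\[
\E\Phi(|Y^1|,\dots,|Y^N|)\le\E\Phi(cG^1,\dots,cG^N)
\]
for every convex $\Phi:\R_+^N\to\R_+$ that is nondecreasing in each variable.

\begin{lemma}\label{lem:convex}
The following hold.
\begin{enumerate}
\item If $|Y^i|\le c$ for all $i$, then $\nnorm Y_*\le c$. The triangle inequality holds for $\nnorm\cdot_*$, also for series and integrals.
\item The family with all entries equal to $\av j|Y^j|$ has norm at most $\nnorm Y_*$.
\item Let $B=(B^i)_i$ and $Y=\int_s^tH_q\,dB_q\in(\R^d)^N$, where the adapted matrix $H_q$ has operator norm at most $c$. Then $\nnorm Y_*\le c\sqrt{t-s}$.
\item If $\nnorm Y_*\le1$, $m\ge2$ and $(c_i)\in\R_+^N$, then
\begin{gather*}
\nnorm{\sum_ic_i|Y^i|}_m\lesssim\sum_ic_i+\Big(m\sum_ic_i^2\Big)^{1/2},\\
\nnorm{\Big(\av i|Y^i|^2\Big)^{1/2}}_m\lesssim1+\sqrt{m/N}.
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (1) follows from monotonicity and Jensen's inequality. For (2), average over cyclic shifts of the indices. For (3), add $\int_s^t(c^2-H_qH_q^\top)^{1/2}dB'_q$ to $Y$, where $B'$ is an independent Brownian motion. The sum is Gaussian with covariance $c^2(t-s)\mathrm{Id}$, and its conditional expectation given the original variables is $Y$. Now apply Jensen's inequality. In (4) we may replace $Y$ by $2G$, and then both bounds follow from Gaussian concentration.
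\end{proof}

\subsection{Estimates on the particle system}
For an interval $I=[s,t]$ we write $Y_I=Y_t-Y_s$ for the increment of a process, and put
\[
\xi^i_I=1+|Z^i_t-\Gamma_{t-s}Z^i_s|_{t-s},\qquad Z^{ij}=(Z^i,Z^j).
\]

\begin{lemma}\label{lem:apriori}
Start the particles at time $s$ from any deterministic configuration, and let $I=[s,t]$. Let $g_r$ be smooth functions on $\R^{2D}$, continuous in $r$, with $\norm{g_r}_{-\beta}\le1$. Then
\begin{gather*}
\nnorm{\Big(\av{j\ne i}\int_Ig_r(Z^{ij}_r)\,dr\Big)_i}_*\lesssim|I|^{1-\beta/2},\\
\nnorm{(\xi_I^i)_i}_*\lesssim1,\qquad|\E g_t(Z^{12}_t)|\lesssim|I|^{-\beta/2}.
\end{gather*}
\end{lemma}
By the Markov property, the same bounds hold conditionally on the past at time $s$.

\begin{proof}
Let $\cD$ be the least constant such that $\nnorm{(Q^i_I)_i}_*\le\cD|I|^{1-\beta/2}$ for all intervals and all starting configurations. It is finite because $K$ is bounded. For a continuous semimartingale $Y$ and $\sigma=r'-r>0$, integration by parts gives
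\begin{equation}\label{eq:ibp}
\Big|\int_r^{r'}\Gamma_{r'-q}\iota\,dY_q\Big|_\sigma\lesssim\sigma^{-1/2}|Y_{r'}-Y_r|+\sigma^{-3/2}\int_r^{r'}|Y_q-Y_r|\,dq.
\end{equation}

Fix $r\in(s,t]$, and put $r_k=r-2^{-k}(r-s)$ and $\sigma_k=r_{k+1}-r_k=r-r_{k+1}$. Let $Z^{i,k}$ follow the free dynamics driven by $B^i$, starting from $Z^i_{r_k}$ at time $r_k$. By \eqref{eq:ibp} with $Y=Q^i$, the quantities $\zeta^i_k=|Z^i_{r_{k+1}}-Z^{i,k}_{r_{k+1}}|_{\sigma_k}$ satisfy
\[
\nnorm{(\zeta^i_k)_i}_*\lesssim\cD\sigma_k^{(1-\beta)/2}.
\]
For $i\ne j$, It\^o's formula gives
\begin{align*}
P_{r-r_{k+1}}g_r(Z^{ij}_{r_{k+1}})-P_{r-r_k}g_r(Z^{ij}_{r_k})
&=\int_{r_k}^{r_{k+1}}\nabla P_{r-q}g_r(Z^{ij,k}_q)\cdot d(B^i,B^j)_q\\
&\quad+P_{\sigma_k}g_r(Z^{ij}_{r_{k+1}})-P_{\sigma_k}g_r(Z^{ij,k}_{r_{k+1}}).
\end{align*}
The last line is $O(\sigma_k^{-\beta/2}(\zeta_k^i+\zeta_k^j))$ by Lemma~\ref{lem:free}(2). Summing over $k$, we obtain
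\begin{equation}\label{eq:telescope}
g_r(Z^{ij}_r)=P_{r-s}g_r(Z^{ij}_s)+\int_s^rh^{ij}_{q,r}\cdot d(B^i,B^j)_q+e^{ij}_r.
\end{equation}
The first term is $O((r-s)^{-\beta/2})$. The integrand is adapted, with $|h^{ij}_{q,r}|\lesssim(r-q)^{-(1+\beta)/2}$. By Lemma~\ref{lem:convex}(1) and (2),
\[
\nnorm{\Big(\av{j\ne i}|e^{ij}_r|\Big)_i}_*\lesssim\cD\sum_k\sigma_k^{1/2-\beta}\lesssim\cD(r-s)^{1/2-\beta}.
\]

Now integrate \eqref{eq:telescope} in $r$ and average over $j$. By the stochastic Fubini theorem the martingale terms take the form $\int_IH_q\,dB_q$. The diagonal blocks of $H_q$ are $O(|I|^{(1-\beta)/2})$, and the other blocks are $N$ times smaller. So its operator norm is $O(|I|^{(1-\beta)/2})$, and Lemma~\ref{lem:convex}(3) gives
\begin{equation}\label{eq:absorb}
\nnorm{\Big(\av{j\ne i}\int_Ig_r(Z^{ij}_r)\,dr\Big)_i}_*\lesssim|I|^{1-\beta/2}+\cD|I|^{3/2-\beta}.
\end{equation}
Apply this with $g$ a multiple of $K$, after cutting $I$ into at most $1+T/\tau_0$ pieces of length at most $\tau_0$. As $3/2-\beta>1$, we get
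\[
\cD\le C(1+T/\tau_0)+C\tau_0^{1/2-\beta}\cD.
\]
For small $\tau_0$ this gives $\cD\lesssim1$, and the first claim follows from \eqref{eq:absorb}. The second follows from \eqref{eq:ibp} with $Y=B^i+Q^i$. For the third, take expectations in \eqref{eq:telescope}, using $\E\zeta^i_k\lesssim\sigma_k^{(1-\beta)/2}$.
\end{proof}

Let $\bar Z$ solve the limit SDE $d\bar Z=L\bar Z\,dt+\iota(b_t(\bar Z)\,dt+dB)$, so that $\bar Z_t$ has law $f_t$. Since $K$ is smooth, $(Z^1,Z^2)$ converges to two independent copies of $\bar Z$ as $N\to\infty$ \cite{Sznitman}. Hence the bound of Lemma~\ref{lem:apriori} on a single $\xi^i_I$ also holds for the corresponding quantity $\bar\xi_I$ of $\bar Z$. For $I=[0,t]$ it holds conditionally on $\bar Z_0$. In particular, for smooth $g$,
\begin{equation}\label{eq:limitbounds}
\E\bar\xi_I\lesssim1,\qquad\ip{|z|^p}{f_t}\lesssim1,\qquad|\ip g{f_t\otimes f_t}|\lesssim t^{-\beta/2}\norm g_{-\beta}.
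\end{equation}

\begin{lemma}\label{lem:drift}
The limit drift can be written as
\begin{equation}\label{eq:split}
b_t=b'_t+b''_t,\qquad\norm{b'_t}_{-\beta}\lesssim1,\qquad\norm{b''_t}_\infty\lesssim t^{-\beta/2},
\end{equation}
with both parts smooth in space and continuous in time. Moreover,
\begin{equation}\label{eq:Aapriori}
\nnorm{\Big(\av i|A^i_I|^2\Big)^{1/2}}_m\lesssim|I|^{1-\beta/2}\qquad\text{for }2\le m\le N.
\end{equation}
\end{lemma}
\begin{proof}
Write $K=K'+K''$, where $K'=\sum_{j\ge0}(\Delta_j\otimes S_j)K$ and $K''=\sum_{j\ge1}(S_{j-1}\otimes\Delta_j)K$. The $j$th term of each series is $O(2^{j\beta})$. So $K'(\cdot,z')$ is bounded in $\CC^{-\beta}$ uniformly in $z'$, and $K''(z,\cdot)$ is bounded in $\CC^{-\beta}$ uniformly in $z$. Integrating the second variable against $f_t$ and using \eqref{eq:limitbounds} gives \eqref{eq:split}.

For \eqref{eq:Aapriori}, apply Lemma~\ref{lem:apriori} to $K$ and to $b'_r$, bound the integral of $b''_r$ directly, and use Lemma~\ref{lem:convex}(4).
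\end{proof}

\subsection{Estimates on the backward equation}
Fix $t\le T$ and $c\ge0$. For a function $h_s(z)$ on $[0,t)\times(\R^D)^n$, let $\hn h_c$ be the least $H$ such that $|h_s(z)|\le H(t-s)^{-c}$ and
\[
|h_s(z)-h_{s'}(z')|\le H(t-s')^{-c-1/4}\big((s'-s)^{1/4}+\rho(z'-\Gamma_{s'-s}z)^{1/2}\big)
\]
for all $s\le s'<t$ and all $z,z'$. Then $\hn{hh'}_{c+c'}\le2\hn h_c\hn{h'}_{c'}$.

\begin{lemma}\label{lem:schauder}
Let $\bar P_{s,t}$ be the transition operators of $dZ=LZ\,dt+\iota(b_t(Z)\,dt+dB)$ on $(\R^D)^n$, where $b$ is any drift as in \eqref{eq:split}. Let $\psi$ be smooth and $u_s=\bar P_{s,t}\psi$. Then, for $a\in\{-\beta,0\}$,
\begin{gather*}
[u_s]_{3/2}\lesssim(t-s)^{(a-3/2)/2}[\psi]_a,\qquad\hn{\nabla u}_{(1-a)/2}\lesssim[\psi]_a,\\
\hn u_0\lesssim\norm\psi_\infty,\qquad\hn u_{\beta/2}\lesssim\norm\psi_{-\beta}.
\end{gather*}
The constants depend also on $n$.
\end{lemma}
\begin{proof}
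Duhamel's formula reads $u_s=P_{t-s}\psi+\int_s^tP_{r-s}F_r\,dr$, where $F_r=b_r\cdot\nabla u_r$. By Lemma~\ref{lem:free}(4), $F_r$ is the sum of a term of size $O([u_r]_{3/2})$ in $\CC^{-\beta}$ and a term of size $O(r^{-\beta/2}[u_r]_{3/2})$ in $\mathrm L^\infty$. Since $r\ge r-s$, for $c\in\{1/2,3/2\}$ and $k\in\{0,1\}$ we get
\begin{equation}\label{eq:duhamel}
\begin{aligned}
\norm{P_{r-s}F_r}_c&\lesssim(r-s)^{-(c+\beta)/2}[u_r]_{3/2},\\
\norm{\nabla^kP_{r-s}F_r}_\infty&\lesssim(r-s)^{-(k+\beta)/2}[u_r]_{3/2}.
\end{aligned}
\end{equation}
Both $(3/2+\beta)/2$ and $(3/2-a)/2$ are less than $1$. So the singular Gr\"onwall inequality gives the first claim.

For the other claims let $k\in\{0,1\}$, and normalise the norm of $\psi$ on the right hand side to be $1$. Inserting the first claim in \eqref{eq:duhamel} gives
\[
\norm{\nabla^ku_s}_\infty\lesssim(t-s)^{(a-k)/2},\qquad\norm{\nabla^ku_s}_{1/2}\lesssim(t-s)^{(a-k)/2-1/4}.
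\]
This controls the size of $\nabla^ku$ and its increments in space.

For increments in time we may assume $\sigma=s'-s\le t-s'$, as otherwise the bound on the size suffices. Write $u_s=P_\sigma u_{s'}+\int_s^{s'}P_{r-s}F_r\,dr$. Lemma~\ref{lem:free}(3) and \eqref{eq:duhamel} give
\[
\norm{\nabla^ku_s-(\nabla^ku_{s'})\circ\Gamma_\sigma}_\infty\lesssim\sigma^{1/4}(t-s')^{(a-k)/2-1/4}+\sigma^{1-(k+\beta)/2}(t-s')^{(a-3/2)/2}.
\]
The second term is at most a constant times the first, because $\beta<1/2$.
\end{proof}
From now on $\bar P$ refers to one or two independent copies of the limit SDE, unless stated otherwise.

\section{Fluctuations of the drift}\label{sec:fluct}
Put $\eps=N^{-1/2}$ and $\nu_t=\mu^N_t-f_t$. Define
\[
\eta=\tfrac14(\tfrac12-\beta),\qquad\gamma=\tfrac34+\eta,\qquad\text{so that }1-\tfrac\beta2=\gamma+\eta.
\]
We use the truncated norm $\nnorm Y_{(N)}=\sup_{2\le m\le N}m^{-1/2}\nnorm Y_m$. The two quantities to be estimated are
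\[
\cA(t)=\eps+\sup_{I\subset[0,t]}|I|^{-\gamma}\nnorm{\av i|A^i_I|}_{(N)},\qquad\cM(t)=\sup_{\norm\psi_\infty\le1}\nnorm{\ip\psi{\nu_t}},
\]
where $\psi$ is smooth. Both are finite, and $\cA$ is nondecreasing. By \eqref{eq:A},
\begin{equation}\label{eq:perturbed}
dZ^i_t=LZ^i_t\,dt+\iota\big(b_t(Z^i_t)\,dt+dA^i_t+dB^i_t\big).
\end{equation}

\subsection{Integrals against the drift error}
For an interval $J$ with left half $J^-$ and right half $J^+$, and an interval $I$, define
\[
E_J=\frac1{N^2}\sum_{i,j}|A^i_{J^-}|\,(\xi^i_{J^+}+\xi^j_{J^+}),\qquad\Xi_I=\av i|A^i_I|+\sum_J\Big(\frac{|J|}{|I|}\Big)^{1/4}E_J.
\]
The last sum runs over all dyadic subintervals $J$ of $I$, including $I$ itself.

\begin{lemma}\label{lem:young}
Let $I\subset[0,t]$. Then $\nnorm{\Xi_I}_{(N)}\lesssim\cA(t)|I|^\gamma$. Moreover, suppose that continuous processes $h^{ij}$ satisfy $|h^{ij}|\le H$ on $I$ and
\[
|h^{ij}_{J^+}|\le H(|J|/|I|)^{1/4}(\xi^i_{J^+}+\xi^j_{J^+})
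\]
for all dyadic $J\subset I$. Then, pathwise,
\[
\frac1{N^2}\sum_{i,j}\Big|\int_Ih^{ij}\,dA^i\Big|\le H\,\Xi_I.
\]
\end{lemma}
\begin{proof}
Consider Riemann sums evaluated at right endpoints. They converge because $A^i$ is continuously differentiable. Bisecting $J$ changes the sum by $-h^{ij}_{J^+}A^i_{J^-}$, and the pathwise bound follows.

To estimate $E_J$, condition on the past at the midpoint of $J$. The numbers $a_i=|A^i_{J^-}|$ are then known. With $\bar a=\av ia_i$ we have $E_J=\sum_ic_i\xi^i_{J^+}$, where $c_i=(a_i+\bar a)/N$. Lemmas~\ref{lem:convex}(4) and \ref{lem:apriori}, followed by \eqref{eq:Aapriori}, give for $2\le m\le N$
\[
\nnorm{E_J}_m\lesssim\nnorm{\bar a}_m+\sqrt m\,\eps\nnorm{\Big(\av ia_i^2\Big)^{1/2}}_m\lesssim\sqrt m\,\cA(t)|J|^\gamma.
\]
There are $2^k$ intervals of generation $k$, and $\sum_k2^{k(1-1/4-\gamma)}<\infty$.
\end{proof}

Let $I_l=[t-2^{-l}t,\,t-2^{-l-1}t]$ and $\Theta_t=\sum_{l\ge0}|I_l|^{-1/2}\Xi_{I_l}$, with $\Theta_0=0$. Lemma~\ref{lem:young} and \eqref{eq:linearise} show that, simultaneously for all functions $h$ on $[0,t)\times\R^D$,
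\begin{equation}\label{eq:pathwise}
\Big|\av i\int_0^th_s(Z^i_s)\cdot dA^i_s\Big|\lesssim\hn h_{1/2}\,\Theta_t.
\end{equation}
Bounding $\cA$ at the right endpoint of $I_l$ by its average over $I_{l+1}$, we also get
\begin{equation}\label{eq:Theta}
\nnorm{\Theta_t}_{(N)}\lesssim\int_0^t(t-r)^{\gamma-3/2}\cA(r)\,dr.
\end{equation}

\subsection{From the drift error to the empirical measure}
For smooth $\psi$ define the random linear functionals
\[
\cR_t(\psi)=\av i\int_0^t\nabla\bar P_{s,t}\psi(Z^i_s)\cdot dA^i_s,\qquad M_t(\psi)=\ip\psi{\nu_t}-\cR_t(\psi).
\]
By \eqref{eq:pathwise} and Lemma~\ref{lem:schauder},
\begin{equation}\label{eq:R}
|\cR_t(\psi)|\lesssim[\psi]_0\,\Theta_t\lesssim\min(\norm\psi_\infty,\operatorname{Lip}\psi)\,\Theta_t.
\end{equation}
The next proposition says that $M_t$ behaves like the error of an independent sample.

\begin{proposition}\label{prop:laplace}
For smooth $\psi$ with $\norm\psi_\infty\le1$,
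\begin{equation}\label{eq:laplace}
\E\exp\Big(N\big[M_t(\psi)-\ip{\psi^2}{f_t}-C\norm\psi_\infty^2\Theta_t\big]\Big)\le1.
\end{equation}
Moreover, $\cM(t)\lesssim\eps+\nnorm{\Theta_t}_{(N)}$.
\end{proposition}
\begin{proof}
Let $v_s=\bar P_{s,t}e^\psi$ and $U_s=\log v_s$. It\^o's formula and \eqref{eq:perturbed} give
\[
\psi(Z^i_t)-U_0(Z^i_0)-\int_0^t\nabla U_s(Z^i_s)\cdot dA^i_s=\int_0^t\nabla U_s(Z^i_s)\cdot dB^i_s-\frac12\int_0^t|\nabla U_s(Z^i_s)|^2ds.
\]
Sum over $i$ and exponentiate. The right hand side becomes an exponential martingale, with conditional mean $1$ given the initial data. The initial data are independent and $\ip{v_0}{f_0}=\ip{e^\psi}{f_t}$. Therefore
\[
\E\exp\Big(N\ip\psi{\mu^N_t}-\sum_i\int_0^t\nabla U_s(Z^i_s)\cdot dA^i_s\Big)=\ip{e^\psi}{f_t}^N\le e^{N\ip{\psi+\psi^2}{f_t}}.
\]
Next,
\[
\nabla U_s-\nabla\bar P_{s,t}\psi=v_s^{-1}\nabla\bar P_{s,t}(e^\psi-1-\psi)+(v_s^{-1}-1)\nabla\bar P_{s,t}\psi.
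\]
We have $v\ge1/e$, and $\hn{v-1}_0\lesssim\norm\psi_\infty$ by Lemma~\ref{lem:schauder}. The same lemma now shows that the right hand side has $\hn\cdot_{1/2}$ norm $O(\norm\psi_\infty^2)$. So \eqref{eq:pathwise} yields \eqref{eq:laplace}.

Apply \eqref{eq:laplace} to $\pm\lambda\psi$ with $0<\lambda\le1$. With \eqref{eq:R} and Markov's inequality we get
\[
\PP\big(|\ip\psi{\nu_t}|>C\Theta_t+2\lambda\big)\le2e^{-N\lambda^2}.
\]
This also holds for $\lambda>1$, because $|\ip\psi{\nu_t}|\le2$. It gives the required bound on moments of order $m\le N$. For $m>N$ use $2\le2\eps\sqrt m$.
\end{proof}

We shall need test functions that depend on the position of a particle.

\begin{lemma}\label{lem:random}
Let $\psi$ be smooth on $\R^{2D}$, with $|\psi|\le H$ and $|\psi(z,y)-\psi(z',y)|\le H|z-z'|^{2\eta/3}$. Then
\[
\nnorm{\Big(\av i|\ip{\psi(Z^i_t,\cdot)}{\nu_t}|^2\Big)^{1/2}}\lesssim H\cM(t).
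\]
\end{lemma}
\begin{proof}
Let $Y(z)=\ip{\psi(z,\cdot)}{\nu_t}$, and let $Y_k^*$ be the supremum of $|Y|$ on the unit cube at $k\in\mathbb Z^D$. By chaining, $\E\exp((Y_k^*/c)^2)\le2$ for all $k$, with some $c\lesssim H\cM(t)$. Hence
\[
\Sigma=\sum_k(1+|k|)^{-D-1}\exp((Y_k^*/c)^2)
\]
has bounded expectation, and $\exp(|Y(z)|^2/c^2)\lesssim\Sigma\,(1+|z|)^{D+1}$ for all $z$. The arithmetic--geometric mean inequality and H\"older's inequality give
\[
\E\exp\Big(\frac1{(D+2)c^2}\av i|Y(Z^i_t)|^2\Big)\lesssim(\E\Sigma)^{\frac1{D+2}}\Big(\E\av i(1+|Z^i_t|)\Big)^{\frac{D+1}{D+2}}\lesssim1.\qedhere
\]
\end{proof}

\subsection{From the empirical measure to the drift error}
\begin{proposition}\label{prop:closure}
For all $t\le T$ we have $\cA(t)+\cM(t)+\nnorm{\Theta_t}_{(N)}\lesssim\eps$.
\end{proposition}
\begin{proof}
\textbf{Step 1. The corrector.} Fix $I=[s,t]$, and put $\tau=t-s$ and $H=\tau^{(1-\beta)/2}$. For $q\in I$ define, with the two-particle operators,
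\[
w_q=\int_q^t\bar P_{q,r}K\,dr,\qquad\bar w_q(z)=\ip{w_q(z,\cdot)}{f_q}=\int_q^t\bar P_{q,r}b_r(z)\,dr.
\]
Integrate the bounds of Lemma~\ref{lem:schauder} with $a=-\beta$ in $r$. This is possible because $(1+\beta)/2+1/4<1$. We find $|w|\lesssim\sqrt\tau H$ and $|\nabla w|\lesssim H$, and for $q\le q'$ in $I$,
\begin{equation}\label{eq:w}
\begin{aligned}
|w_q(z)-w_q(z')|&\lesssim\sqrt\tau H\tau^{-1/4}\rho(z-z')^{1/2},\\
|\nabla w_q(z)-\nabla w_{q'}(z')|&\lesssim H\tau^{-1/4}\big((q'-q)^{1/4}+\rho(z'-\Gamma_{q'-q}z)^{1/2}\big).
\end{aligned}
\end{equation}
In the second line the part $r\in[q,q']$ of the integral contributes $(q'-q)^{(1-\beta)/2}$, which is at most $H\tau^{-1/4}(q'-q)^{1/4}$. Finally,
\[
\min(1,\tau^{-1/4}\rho(z)^{1/2})\lesssim\tau^{-\eta}|z|^{2\eta/3}.
\]
So Lemma~\ref{lem:random} applies to $\nabla w_q$ with constant $O(H\tau^{-\eta})$, and to $w_q$ with constant $O(\sqrt\tau H\tau^{-\eta})=O(\tau^\gamma)$.

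\textbf{Step 2. It\^o's formula.} Apply It\^o's formula to $w_q(Z^{ij}_q)$ for $i\ne j$, and to $\bar w_q(Z^i_q)$, using \eqref{eq:perturbed}. Let $\nabla_1$ and $\nabla_2$ be the gradients in the two particles, and set
\[
h^{ij}_q=1_{i\ne j}\nabla_1w_q(Z^{ij}_q)-\nabla\bar w_q(Z^i_q),\qquad k^{ij}_q=1_{i\ne j}\nabla_2w_q(Z^{ij}_q).
\]
Then
\begin{equation}\label{eq:ito}
\begin{aligned}
A^i_I&=\ip{w_s(Z^i_s,\cdot)}{\nu_s}-\tfrac1Nw_s(Z^i_s,Z^i_s)\\
&\quad+\av j\int_I\big(h^{ij}dB^i+k^{ij}dB^j\big)+\av j\int_I\big(h^{ij}dA^i+k^{ij}dA^j\big).
\end{aligned}
\end{equation}
We estimate the average over $i$ of the modulus of each term in the norm $\nnorm\cdot_{(N)}$. Write $\cM^*(t)=\sup_{q\le t}\cM(q)$. By Lemma~\ref{lem:random}, the first line contributes $O(\tau^\gamma(\cM^*(t)+\eps))$.

\textbf{Step 3. The martingale term.} This term is a vector $Y=\int_I\mathsf H_q\,dB_q$ in $(\R^d)^N$. The off-diagonal blocks of $\mathsf H_q$ are $O(H/N)$. Its diagonal blocks are
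\[
\av jh^{ij}_q=\ip{\nabla_1w_q(Z^i_q,\cdot)}{\nu_q}+O(H/N).
\]
Thus $\norm{\mathsf H_q}_{\mathrm{op}}\lesssim H$, and Lemma~\ref{lem:random} gives
\[
\eps\nnorm{\norm{\mathsf H_q}_{\mathrm{HS}}}\lesssim H\tau^{-\eta}(\cM(q)+\eps).
\]
It\^o's formula for $|Y|^m$ and H\"older's inequality show that, for $m\ge2$,
\[
\nnorm{\,|Y|\,}_m^2\le\int_I\nnorm{\norm{\mathsf H_q}_{\mathrm{HS}}^2+(m-2)\norm{\mathsf H_q}^2_{\mathrm{op}}}_{m/2}\,dq.
\]
Since $\av i|Y^i|\le\eps|Y|$, this term also contributes $O(\tau^\gamma(\cM^*(t)+\eps))$.

\textbf{Step 4. The remaining integrals.} By \eqref{eq:w} and \eqref{eq:linearise}, the processes $h^{ij}$ and $k^{ji}$ satisfy the hypotheses of Lemma~\ref{lem:young} with constant $O(H)$. For the part involving $\bar w$ we use $\nabla\bar w_q(z)=\E\nabla_1w_q(z,\bar Z_q)$ and $\E\bar\xi_{J^+}\lesssim1$. Hence the last term of \eqref{eq:ito} contributes $O(H\tau^\gamma\cA(t))=O(\tau^{1+3\eta}\cA(t))$.

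\textbf{Step 5. Gr\"onwall estimate.} We have shown, for every $I\subset[0,t]$, that
\[
\nnorm{\av i|A^i_I|}_{(N)}\lesssim|I|^\gamma(\eps+\cM^*(t))+|I|^{1+3\eta}\cA(t).
\]
Cutting $I$ into short pieces absorbs the last term, as in the proof of Lemma~\ref{lem:apriori}. So $\cA(t)\lesssim\eps+\cM^*(t)$. The right hand side of \eqref{eq:Theta} is nondecreasing in $t$, since $\cA$ is. Proposition~\ref{prop:laplace} therefore gives
\[
\cA(t)\lesssim\eps+\int_0^t(t-r)^{\gamma-3/2}\cA(r)\,dr.
\]
As $\gamma>1/2$, the singular Gr\"onwall inequality yields $\cA(T)\lesssim\eps$. The other two bounds follow from \eqref{eq:Theta} and Proposition~\ref{prop:laplace}.
\end{proof}

\section{Propagation of chaos}\label{sec:chaos}
\begin{proof}[Proof of Theorems~\ref{thm:first} and \ref{thm:second} and Proposition~\ref{prop:solutions}]
For smooth $K$ and $\psi$, the estimate \eqref{eq:observables} is contained in Proposition~\ref{prop:closure}. It extends to bounded Borel $\psi$ by a monotone class argument. Steps 1--4 prove \eqref{eq:main} for smooth $K$, and Step 5 removes the smoothness.

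Fix $\theta\ge r_N$. We say that $Y\lesssim y$ \emph{with high probability} if for every $a\ge1$ there is a constant $C_a$ such that $\PP(Y>C_ay)\le C_ae^{-aN\theta^2}$. Since $N\theta^2\gtrsim\log N$, we may combine polynomially many (in $N$) such estimates.

In Steps 1--3 the time $t$ is fixed, and until the end of Step 3 we assume $\theta\le1$. Markov's inequality with a moment of order $\max(2,N\theta^2)$ shows that $\Theta_t\lesssim\theta$ with high probability.

Put $R=\theta^{-\q/p}$. Let $p'=p$ if $p<2$, and $p'=(p+2)/2$ if $p>2$. Let $(\chi_n)_{n\ge0}$ be a smooth partition of unity, with $\chi_0$ supported in $\{|z|\le2\}$ and $\chi_n$ supported in $\{2^{n-1}\le|z|\le2^{n+1}\}$ for $n\ge1$. We only use indices with $2^n\lesssim R$. Set $m_n=2^{-np'}$. Using \eqref{eq:limitbounds} and $\q p'/p<1$, we have
\begin{equation}\label{eq:params}
\ip{\chi_n}{f_t}\lesssim m_n,\qquad\theta\log(2/\theta)\lesssim m_n,\qquad R\theta\le1,\qquad\theta\sum_n2^nm_n^{1/2}\lesssim\theta^\q.
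\end{equation}

\textbf{Step 1. One shell.} Let $\mathcal H$ be the space of real trigonometric polynomials on $(\R/8\mathbb Z)^D$ with frequencies at most $1/\theta$. For $g\in\mathcal H$ put $T_ng(z)=\chi_n(z)g(2^{-n}z)$. We claim that with high probability
\begin{equation}\label{eq:shell}
\sup\{|M_t(T_ng)|:g\in\mathcal H,\ \norm g_{\mathrm W^{1,\infty}}\le1\}\lesssim\theta m_n^{1/2}.
\end{equation}

The standard Gaussian element of $\mathcal H$ for the $\mathrm H^1$ inner product is stationary. Its pointwise variance $V$ satisfies
\[
V\lesssim\sum_{k\in\mathbb Z^D,\ |k|\lesssim1/\theta}(1+|k|)^{-2}\lesssim N\theta^2,
\]
by the definition of $r_N$. Let $\omega$ be this Gaussian element divided by $\sqrt V$, and let $\pi$ be the law of $\omega$. By Bernstein's inequality, $\norm\omega_\infty$ is at most twice the maximum of $|\omega|$ on a grid of $O(\theta^{-D})$ points. So there is $1\le\Lambda\lesssim\sqrt{\log(2/\theta)}$ such that $\norm\omega_\infty\le\Lambda$ with probability at least $1/2$.

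Take $\lambda=c_0\theta m_n^{-1/2}$. By \eqref{eq:params} we can fix $c_0>0$ so small that $2\lambda\Lambda\le1$. On $\mathcal B=\{h\in\mathcal H:\norm h_\infty\le2\Lambda\}$ define
\[
F(h)=N\big[\lambda M_t(T_nh)-\lambda^2\ip{(T_nh)^2}{f_t}-4C\lambda^2\Lambda^2\Theta_t\big],
\]
where $C$ is the constant in \eqref{eq:laplace}. Then $\E\int_{\mathcal B}e^Fd\pi\le1$. Hence $\log\int_{\mathcal B}e^Fd\pi\lesssim N\theta^2$ with high probability.

Given $g$ as in \eqref{eq:shell}, let $\pi_g$ be the law of $g+\omega$ conditioned on $\norm\omega_\infty\le\Lambda$. It is supported in $\mathcal B$. The conditioning event is symmetric, so $\pi_g$ has mean $g$, and its relative entropy with respect to $\pi$ is at most
\[
\log2+\tfrac12V\norm g_{\mathrm H^1}^2\lesssim N\theta^2.
\]
Also $\int h(y)^2\,\pi_g(dh)\lesssim1$ for each $y$. By Jensen's inequality, $\int F\,d\pi_g$ is at most this entropy plus $\log\int_{\mathcal B}e^Fd\pi$. Thus, with high probability and simultaneously for all $g$,
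\[
\lambda M_t(T_ng)\lesssim\lambda^2(m_n+\Lambda^2\theta)+\theta^2\lesssim\theta^2.
\]
This proves \eqref{eq:shell}.

\textbf{Step 2. Compactly supported test functions.} Consider smooth $\psi$ with $\psi(0)=0$ and $\operatorname{Lip}\psi\lesssim1$, supported in a ball of radius $O(R)$ about the origin. We claim that with high probability all such $\psi$ satisfy
\begin{equation}\label{eq:inner}
|\ip\psi{\nu_t}|\lesssim\theta^\q.
\end{equation}

Cut off $y\mapsto2^{-n}\psi(2^ny)$ between $|y|=2$ and $|y|=3$, and extend it periodically. Convolve it with a band-limited approximate identity at scale $\theta$. This produces $g_n\in\mathcal H$ with $\norm{g_n}_{\mathrm W^{1,\infty}}\lesssim1$ and
\[
\psi=\sum_n2^nT_ng_n+\psi',\qquad|\psi'|\lesssim\theta\sum_n2^n\chi_n\lesssim1.
\]
By linearity,
\[
\ip\psi{\nu_t}=\sum_n2^nM_t(T_ng_n)+\cR_t(\psi)-\cR_t(\psi')+\ip{\psi'}{\nu_t}.
\]
The sum is $O(\theta^\q)$ by \eqref{eq:shell} and \eqref{eq:params}. The next two terms are $O(\theta)$ by \eqref{eq:R}. Finally, \eqref{eq:shell} with $g=1$ and \eqref{eq:R} give $\ip{\chi_n}{\mu^N_t}\lesssim m_n$. So the last term is $O(\theta\sum_n2^nm_n)=O(\theta^\q)$.

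\textbf{Step 3. The tails.} Let $\varphi$ be $1$-Lipschitz with $\varphi(0)=0$. To compute $\W$ we may assume that it is infinitely differentiable. Using a cutoff at scale $R$, write $\varphi=\varphi^\flat+\varphi^\sharp$. Both parts have Lipschitz constant $O(1)$, the part $\varphi^\flat$ is supported in $\{|z|\le2R\}$, and $\varphi^\sharp$ vanishes on $\{|z|\le R\}$. We apply \eqref{eq:inner} to $\varphi^\flat$ at time $t$, and to $\varphi^\flat\circ\Gamma_t$ at time $0$.

Put $\zeta^i=|Z^i_t-\Gamma_tZ^i_0|$ and $a_i=1_{|\Gamma_tZ^i_0|>R/2}$. Then
\[
|\varphi^\sharp(Z^i_t)-\varphi^\sharp(\Gamma_tZ^i_0)|\lesssim a_i\zeta^i+(\zeta^i-R/4)_+.
\]
Given the initial data, the right hand side is a convex nondecreasing function of $\zeta^i$. By Lemma~\ref{lem:apriori}, the positive exponential moments of its average over $i$ can only increase when each $\zeta^i$ is replaced by $CG^i$. After this replacement the summands are i.i.d.\ and sub-Gaussian, with mean $O(R^{-p})=O(\theta^\q)$. So the average is $O(\theta^\q)$ with high probability. The corresponding expectation for $\bar Z$ is $O(R^{-p})$ as well. Hence, uniformly in $\varphi$,
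\[
|\ip\varphi{\nu_t}-\ip{\varphi\circ\Gamma_t}{\nu_0}|\lesssim\theta^\q
\]
with high probability. We conclude that
\begin{equation}\label{eq:fixedtime}
\W(\mu^N_t,f_t)-\norm{\Gamma_t}\W(\mu^N_0,f_0)\lesssim\theta+\theta^\q\quad\text{with high probability.}
\end{equation}
For $\theta>1$ the left hand side is at most $\av i\zeta^i+C$, and \eqref{eq:fixedtime} follows directly from Lemma~\ref{lem:apriori}.

\textbf{Step 4. The supremum in time.} The estimate \eqref{eq:fixedtime} holds simultaneously on a grid of mesh $TN^{-2}$. Let $t\le T$, and let $s$ be the preceding grid point. By \eqref{eq:limitbounds},
\[
\W(\mu^N_t,f_t)\le\norm{\Gamma_{t-s}}\W(\mu^N_s,f_s)+\av i|Z^i_t-\Gamma_{t-s}Z^i_s|+C\sqrt{t-s}.
\]
Lemma~\ref{lem:apriori} gives $\nnorm{\av i|B^i_I+Q^i_I|}\lesssim|I|^{1/2}$. By chaining,
\[
Y=\sup_I|I|^{-1/4}\av i|B^i_I+Q^i_I|
\]
has $\nnorm Y\lesssim1$. Integrating by parts as in \eqref{eq:ibp}, the average in the previous inequality is $O(\eps Y)$, uniformly in $t$. This is $O(\theta)$ with high probability, and \eqref{eq:main} follows.

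\textbf{Step 5. Removing the smoothness.} Let $K_n$ be as in Proposition~\ref{prop:solutions}. The preceding results apply to $K_n$, uniformly in $n$, with $\beta=-\alpha'$.

Fix $N$, and let $\mathbf b^n$ and $\mathbf P^n$ be the interaction drift and the transition operators of the whole particle system. For smooth $\psi$ on $(\R^D)^N$,
\[
\mathbf P^n_{s,t}\psi-\mathbf P^m_{s,t}\psi=\int_s^t\mathbf P^n_{s,r}\big((\mathbf b^n-\mathbf b^m)\cdot\nabla\mathbf P^m_{r,t}\psi\big)\,dr.
\]
Lemma~\ref{lem:schauder} on $(\R^D)^N$ and Lemma~\ref{lem:free}(4) bound this in $\mathrm L^\infty$ by
\[
C_N\norm{K_n-K_m}_{-\beta}\norm\psi_\infty\int_s^t(r-s)^{-\beta/2}(t-r)^{-3/4}dr\le C_N'\norm{K_n-K_m}_{-\beta}\norm\psi_\infty.
\]
So the finite dimensional distributions converge in total variation. The laws on path space are tight by Lemma~\ref{lem:apriori}, and hence they converge.

By \eqref{eq:observables}, the law of $Z^1_t$ is within $CN^{-1/2}$ of $f^n_t$ in total variation. Therefore, for every $N$,
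\[
\sup_{t\le T}\norm{f^n_t-f^m_t}_{\mathrm{TV}}\le CN^{-1/2}+C_N'\norm{K_n-K_m}_{-\beta}.
\]
Thus $f^n$ converges uniformly in total variation. It also converges uniformly in $\W$, because the $p$th moments are bounded. Interlacing two approximating sequences shows that the limits do not depend on the sequence.

The last bound in \eqref{eq:limitbounds} passes to $f$. It defines $\ip g{f_t\otimes f_t}$ for all $g$ in the closure of the smooth functions in $\CC^{-\beta}$. This closure contains $\nabla\varphi(z)\cdot K(z,z')$ for every smooth $\varphi$, which gives a meaning to the nonlinear term in the weak form of the limit equation. The same bound and dominated convergence allow us to pass to the limit in that weak form. This proves Proposition~\ref{prop:solutions}.

Finally take $K_n=S_nK$, for which $\norm{K_n}_\alpha\lesssim\norm K_\alpha$. The estimate \eqref{eq:observables} passes to the limit by convergence in total variation. The event in \eqref{eq:main} is open in path space and $f^n\to f$ uniformly in $\W$, so \eqref{eq:main} passes to the limit by the portmanteau theorem.
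\end{proof}

\section{Counterexample}\label{sec:counter}
The construction is a homogenisation argument. The odd part of an oscillating kernel correlates each pair of particles, and the even part turns this correlation into a drift. At regularity $-1/2$ every scale contributes the same drift.

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
Our kernels depend only on the first coordinate and point in the first direction, so we may take $d=1$. Let $h=\cos+\sin$ and
\[
W_M(x)=\sum_{k=1}^M\lambda_k^{1/2}h(\lambda_kx),
\]
where $\lambda_1<\lambda_2<\cdots$ are powers of $2$ to be chosen. Each block $\Delta_j$ meets a bounded number of these frequencies. So the full series defines $W\in\CC^{-1/2}$, and $W_M=S_{n_M}W$ when $2^{n_M}=\lambda_M$. The Fourier transform of the heat flow $f_t$ of $f_0$ vanishes at the nonzero integers. Hence $W_M*f_t=0$, and $f$ solves \eqref{eq:limit} for every $M$.

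Let $X^{(M)}\in\R^N$ be the particle system with kernel $W_M$, using the same initial data and noise for all $M$. Fix $N$ and $\lambda_1,\dots,\lambda_{M-1}$, and write $\lambda=\lambda_M$ and $X=X^{(M)}$. Then
\[
dX=\big(\mathbf b(X)+\lambda^{1/2}F(\lambda X)\big)dt+dB,\qquad F_i(x)=\av{j\ne i}h(x_i-x_j),
\]
where the smooth drift $\mathbf b$ comes from $W_{M-1}$.

We have $\frac12\Delta F=-F$. It\^o's formula for $\lambda^{-3/2}F(\lambda X)$ therefore gives
\[
\int_0^t\lambda^{1/2}F(\lambda X_s)\,ds=\int_0^t(F\cdot\nabla F)(\lambda X_s)\,ds+O(\lambda^{-1/2}),
\]
with the error measured in $\mathrm L^2(\PP)$, uniformly in $t\le T$. The $i$th component of $F\cdot\nabla F$ is the trigonometric polynomial $\av{j\ne i}h'(x_i-x_j)(F_i-F_j)$. Its mean over the torus is
\[
c_N=\frac{N-1}{N^2}\cdot\frac1{2\pi}\int_0^{2\pi}h'(x)\big(h(x)-h(-x)\big)\,dx=-\frac{N-1}{N^2}.
\]
Let $\mathbf 1=(1,\dots,1)$, and choose a trigonometric polynomial $F^{(2)}$ with $-\frac12\Delta F^{(2)}=F\cdot\nabla F-c_N\mathbf 1$. It\^o's formula for $\lambda^{-2}F^{(2)}(\lambda X)$ now yields
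\[
\int_0^t\lambda^{1/2}F(\lambda X_s)\,ds=c_Nt\mathbf 1+O(\lambda^{-1/2}).
\]
The drift $\mathbf b$ is Lipschitz and invariant under translation along $\mathbf 1$. By Gr\"onwall's inequality,
\[
X^{(M)}_T-X^{(M-1)}_T-c_NT\mathbf 1\to0\quad\text{in }\mathrm L^2(\PP)\text{ as }\lambda_M\to\infty.
\]

Choose $\lambda_M$ inductively so that this difference has norm at most $2^{-M}$ for all $N\le M$. Then for each fixed $N\ge2$ the sequence $X^{(M)}_T-Mc_NT\mathbf 1$ converges in $\mathrm L^2(\PP)$. So the centre of mass of $\mu^N_T$ tends to $-\infty$ in probability, while that of $f_T$ is fixed. The distance $\W$ is at least the distance between the centres of mass.
\end{proof}

\appendix
\section{The free semigroup}\label{sec:app}
Estimates of the following kind are standard; see \cite{HZZZ} for the kinetic case. We include a proof to cover the friction term and the seminorms.

\begin{lemma}\label{lem:free}
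Let $0<\sigma\le T$ and $a\in\{-\beta,0\}$. The following hold on $(\R^D)^n$, with constants depending also on $n$.
\begin{enumerate}
\item For $c\in\{1/2,3/2\}$ we have $[P_\sigma g]_c\lesssim\sigma^{(a-c)/2}[g]_a$ and $\norm{P_\sigma g}_c\lesssim\sigma^{(a-c)/2}\norm g_a$.
\item We have $\norm{P_\sigma g}_\infty\lesssim\sigma^{-\beta/2}\norm g_{-\beta}$. If $\partial$ is the derivative in a coordinate of weight $k$, then $\norm{\partial P_\sigma g}_\infty\lesssim\sigma^{(a-k)/2}[g]_a$.
\item We have
\[
\norm{P_\sigma g-g\circ\Gamma_\sigma}_\infty\lesssim\sigma^{1/4}\norm g_{1/2},\qquad\norm{\nabla P_\sigma g-(\nabla g)\circ\Gamma_\sigma}_\infty\lesssim\sigma^{1/4}[g]_{3/2}.
\]
\item We have
\begin{gather*}
\norm{\nabla g}_{1/2}\lesssim[g]_{3/2},\qquad|g(z)-g(z')|\lesssim\norm g_{1/2}\rho(z-z')^{1/2},\\
[g]_0\lesssim\min(\norm g_\infty,\operatorname{Lip}g),\qquad\norm{gh}_{-\beta}\lesssim\norm g_{-\beta}\norm h_{1/2}.
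\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
We have $P_\sigma g=(p_\sigma*g)\circ\Gamma_\sigma$, where $p_\sigma$ is a centred Gaussian density. Rescale the coordinates of weight $k$ by $\sigma^{k/2}$. The covariance of $p_\sigma$ then stays in a compact set of positive definite matrices. So on the $j$th block, rescaled to unit size, $\hat p_\sigma$ and its derivatives are $O((1+4^j\sigma)^{-M})$ for every $M$.

In the second order case, composition with $\Gamma_\sigma$ leaves $\nabla_x$ unchanged and replaces $\nabla_v$ by $e^{-\kappa\sigma}\nabla_v+O(\sigma)\nabla_x$. Note that $\sigma2^{3j}=2^j(4^j\sigma)$. Thus in both cases, for any derivative $\partial$ of total weight $k\ge0$,
\begin{equation}\label{eq:block}
\norm{\partial P_\sigma\Delta_jg}_\infty\lesssim2^{jk}(1+4^j\sigma)^{-M}\norm{\Delta_jg}_\infty.
\end{equation}
When $j=0$ and $k>0$, we may replace $\norm{\Delta_0g}_\infty$ by $\norm{\nabla_z\Delta_0g}_\infty$. Summing over $j$ gives (2). It also gives $\norm{\nabla_xP_\sigma g}_\infty\lesssim\sigma^{-3/4}[g]_{3/2}$ in the second order case.

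Bernstein's inequality and \eqref{eq:block} with $k=0$ and $k=6$ give
\[
\norm{\Delta_lP_\sigma\Delta_jg}_\infty\lesssim\min(1,2^{6(j-l)})(1+4^j\sigma)^{-M}\norm{\Delta_jg}_\infty,
\]
with the same replacement allowed when $j=0<l$. Bound the minimum by $2^{c(j-l)}$ and sum over $j$. This gives (1); the low frequency part of $[P_\sigma g]_c$ is estimated in the same way.

The first three bounds in (4) follow from Bernstein's inequality. For the product, the spectral supports give
\[
S_j(gh)=S_j(h\,S_{j+3}g)+\sum_{l>j+3}S_j\big((h-S_{l-4}h)\Delta_lg\big).
\]
This is $O(2^{j\beta}+\sum_l2^{l(\beta-1/2)})\norm g_{-\beta}\norm h_{1/2}$, which suffices because $\beta<1/2$.

Finally $\int\rho^{1/2}p_\sigma\lesssim\sigma^{1/4}$, so $\norm{p_\sigma*g-g}_\infty\lesssim\sigma^{1/4}\norm g_{1/2}$. Apply this to $g$ and to $\nabla g$, and use the bound on $\nabla_xP_\sigma g$ above, to obtain (3).
\end{proof}

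\begin{thebibliography}{99}
\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, On optimal matchings, \emph{Combinatorica} 4 (1984).
\bibitem{BL} S. Bobkov and M. Ledoux, A simple Fourier analytic proof of the AKT optimal matching theorem, \emph{Ann. Appl. Probab.} 31 (2021).
\bibitem{BIR} L. Bondi, E. Issoglio and F. Russo, Interacting particles in random irregular media, arXiv:2610.39903.
\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang, Mean field limit and quantitative estimates with singular attractive kernels, \emph{Duke Math. J.} 172 (2023).
\bibitem{CG} O. Catoni and I. Giulini, Dimension-free PAC-Bayesian bounds for matrices, vectors, and linear least squares regression, arXiv:1712.02747.
\bibitem{CRT} N. Cazacu, A. Richard and M. Toma\v sevi\'c, Uniform-in-time propagation of chaos for singular $L^k$ interaction kernels with rates, arXiv:2610.15852.
\bibitem{CJM} P.-E. Chaudru de Raynal, J.-F. Jabir and S. Menozzi, Multidimensional stable driven McKean--Vlasov SDEs with distributional interaction kernel: a regularization by noise perspective, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} (2025).
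\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola, Well-posedness of the transport equation by stochastic perturbation, \emph{Invent. Math.} 180 (2010).
\bibitem{FIR} F. Flandoli, E. Issoglio and F. Russo, Multidimensional stochastic differential equations with distributional drift, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{FG} N. Fournier and A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015).
\bibitem{GLM} L. Galeati, K. L\^e and A. Mayorcas, Quantitative propagation of chaos for singular interacting particle systems driven by fractional Brownian motion, arXiv:2403.05454.
\bibitem{Hajek} B. Hajek, Mean stochastic comparison of diffusions, \emph{Z. Wahrsch. Verw. Gebiete} 68 (1985).
\bibitem{HJMRZ} Z. Hao, J.-F. Jabir, S. Menozzi, M. R\"ockner and X. Zhang, Propagation of chaos for moderately interacting particle systems related to singular kinetic McKean--Vlasov SDEs, arXiv:2405.09195.
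\bibitem{HRZ} Z. Hao, M. R\"ockner and X. Zhang, Strong convergence of propagation of chaos for McKean--Vlasov SDEs with singular interactions, arXiv:2204.07952.
\bibitem{HZZ} Z. Hao, X. Zhang and X. Zhao, Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels, arXiv:2607.13379.
\bibitem{HZZZ} Z. Hao, X. Zhang, R. Zhu and X. Zhu, Singular kinetic equations and applications, arXiv:2108.05042.
\bibitem{Henry} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{HHMT} J. Hoeksema, T. Holding, M. Maurelli and O. Tse, Large deviations for singularly interacting diffusions, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).
\bibitem{Holding} T. Holding, Propagation of chaos for H\"older continuous interaction kernels via Glivenko--Cantelli, arXiv:1608.02877.
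\bibitem{IPRT} E. Issoglio, S. Pagliarani, F. Russo and D. Trevisani, Degenerate McKean--Vlasov equations with drift in anisotropic negative Besov spaces, arXiv:2401.09165.
\bibitem{JW16} P.-E. Jabin and Z. Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, \emph{J. Funct. Anal.} 271 (2016).
\bibitem{JW18} P.-E. Jabin and Z. Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels, \emph{Invent. Math.} 214 (2018).
\bibitem{KP} H. Kremp and N. Perkowski, Rough weak solutions for singular L\'evy SDEs, preprint (2023).
\bibitem{Lacker18} D. Lacker, On a strong form of propagation of chaos for McKean--Vlasov equations, \emph{Electron. Commun. Probab.} 23 (2018).
\bibitem{Lacker23} D. Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions, \emph{Probab. Math. Phys.} 4 (2023).
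\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{Sznitman} A.-S. Sznitman, Topics in propagation of chaos, in Lecture Notes in Math. 1464, Springer, 1991.
\bibitem{VW} A. van der Vaart and J. Wellner, \emph{Weak Convergence and Empirical Processes}, Springer, 1996.
\end{thebibliography}
\end{document}
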